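\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\begin{document}

\title{Spectral multiplicities for interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sets of spectral multiplicities of ergodic interval exchange transformations are shown to be exactly the non-empty finite subsets of $\mathbb N$. Each such set is realized by a uniquely ergodic weakly mixing interval exchange, and also by a weakly mixing translation flow.
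\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an exchange of $N$ intervals, that is, a bijection of $[0,1)$ which is a translation on each atom of a partition into $N$ half-open intervals. Assume that $T$ is ergodic for Lebesgue measure. The Koopman operator
$$
U_TF:=F\circ T
$$
will be considered on the space $L^2_0$ of functions with zero mean. We write $\cM(T)$ for the set of essential values of its multiplicity function, and use the same notation for flows. Oseledets \cite{Os} (see also \cite[Chapter 13]{CFS}) proved that
\begin{equation}\label{os}
\cM(T)\subset\{1,\dots,N\}.
\end{equation}
He also found interval exchanges whose spectrum is not simple. This leads to the spectral multiplicity problem for this class:
\begin{equation}\label{problem}
\text{\it which finite sets are equal to $\cM(T)$ for an ergodic interval exchange $T$?}
\end{equation}

A typical interval exchange has a simple spectrum \cite{KaS}, \cite{Ve2}. Robinson \cite{Ro} realized the sets $\{1,n\}$, and Ageev \cite{Ag1} realized all finite sets that contain $1$. Ageev's theorem is the full answer when $U_T$ acts on the whole of $L^2$, because the constants then force the value $1$. On $L^2_0$ it leaves open every set without $1$. Such sets have been obtained for other transformations and flows by means of Cartesian powers and auxiliary group actions: see \cite{Ag2}, \cite{Ry1}, \cite{Ag3}, \cite{Da1}, \cite{KaL}, \cite{Da2}, \cite{Ry2}, \cite{DaL} and the survey \cite{Da3}. Those constructions do not produce interval exchanges. To our knowledge, no ergodic interval exchange with $1\notin\cM(T)$ was known. In particular, Rokhlin's problem on homogeneous spectrum was open in this class, even for multiplicity $2$.

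We give a complete answer to \eqref{problem}.

\begin{theorem}\label{main}
For every non-empty finite set $E\subset\mathbb N$ there is a uniquely ergodic weakly mixing interval exchange $T$ with $\cM(T)=E$. If $E=\{n\}$ then $6n$ intervals suffice.
\end{theorem}

By \eqref{os}, no other sets occur, and the number $6n$ is optimal up to a constant factor. The same proof works in continuous time.

\begin{theorem}\label{flows}
For every non-empty finite set $E\subset\mathbb N$ there is a compact translation surface whose vertical flow $T$ is weakly mixing and satisfies $\cM(T)=E$.
\end{theorem}

We follow the scheme by which Danilenko and Ryzhikov \cite{DaR} solved the multiplicity problem in infinite measure. It goes back to \cite{Os}, \cite{Ro}, \cite{GKLL}, \cite{KwL}, \cite{KaL} and \cite{Da2}. One starts from a system with homogeneous spectrum of a multiplicity $n\in E$. One extends it by an Abelian cocycle which a symmetry of the system twists by a group automorphism $v$. Weak limits of powers show that each non-trivial character contributes a simple spectrum, and that different $v$-orbits of characters contribute disjoint spectra. A suitable quotient of the extension then has the multiplicities $E$.

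The initial system in \cite{DaR} is $T^{\odot(n-1)}\times T$. It is of no use here, since it does not act on an interval and, in finite measure, has extra multiplicities caused by the constants. Our main new step is to replace it with an $n$-point extension of an exchange of three intervals. The cocycle of this extension is not a coboundary. Nevertheless, each of its non-trivial weighted operators is unitarily equivalent to the Koopman operator of the base on $L^2_0$. The cocycle is a limit of coboundaries. Two consecutive transfer functions differ essentially by a phase that is constant on each of two towers of heights $h$ and $h+1$. Away from the point $1$, these towers carry almost disjoint spectra, so the phase hardly changes spectral measures. On the other hand, it damps the invariant vector by a fixed factor at each step.

Approximation by towers of heights $h$ and $h+1$ is due to Katok and Stepin \cite{KaS}, \cite{Ka}. Step cocycles whose jumps are lacunary sums of multiples of the rotation number appear in \cite{Ve1} and \cite{GuP}, and differences of two translated indicators were studied in \cite{Co}. The passage to the limit in Section 3 is in the spirit of Kakutani's theorem on equivalence of product measures.

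\section{Preliminaries and notation}

We treat transformations and flows together. The group of times $\A$ is either $\Z$ or $\R$, with counting or Lebesgue measure. Time intervals are understood as subsets of $\A$. The dual group $\widehat\A$ is written multiplicatively. Two unitary representations of $\A$ are \emph{disjoint} if their maximal spectral types are mutually singular. Equivalently, they have no non-zero bounded intertwining operator.

Identify $\T=\R/\Z$ with $[0,1)$, and let $|y|_\T$ be the distance from $y$ to $\Z$. Fix an irrational $\alpha$ with unbounded partial quotients and put $Rx:=x+\alpha$. Choose irreducible fractions $\alpha_j$ with denominators $q_j\to\infty$ such that $\varepsilon_j:=q_j^2|\alpha-\alpha_j|\to0$. Then
\begin{equation}\label{close}
|i\alpha-i\alpha_j|\le\varepsilon_j/q_j\quad(0\le i\le q_j),\qquad\text{and so}\qquad |q_j\alpha|_\T\le\varepsilon_j/q_j.
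\end{equation}
The arcs $[m/q_j,(m+1)/q_j)$ are called \emph{cells}. Their midpoints are
$$
x_{j,i}:=i\alpha_j+\frac1{2q_j},\qquad 0\le i<q_j.
$$

A \emph{step function} on $\T$ is constant on each of finitely many arcs $[c,c')$ that partition $\T$. For step functions $\varphi$ with values in an Abelian group and $\xi$ with values in a unitary group $U(N)$, we put
\begin{align*}
\varphi^{(k)}&:=\varphi+\varphi\circ R+\dots+\varphi\circ R^{k-1},&
\Sigma_j(\varphi)&:=\varphi(x_{j,0})+\dots+\varphi(x_{j,q_j-1}),\\
\xi^{(k)}&:=\xi\cdot(\xi\circ R)\cdots(\xi\circ R^{k-1}),&
\Theta_j(\xi)&:=\xi(x_{j,0})\cdots\xi(x_{j,q_j-1}).
\end{align*}
An infinite set $\cJ\subset\mathbb N$ is \emph{adapted} to a step function if $|q_jc|_\T\to0$ along $\cJ$ for each discontinuity $c$ of this function. If $|q_jc|_\T<1/4$ for both endpoints $c$ of an arc $C$ of length $|C|$, then
\begin{equation}\label{count}
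\Sigma_j(1_C)\text{ is the integer nearest to }q_j|C|.
\end{equation}

Let $f:\T\to\A$ be a step function with $f\ge1$. Endow
$$
X:=\{(x,s)\in\T\times\A\mid 0\le s<f(x)\}
$$
with the normalized product measure $\mu$. The \emph{special action} $T=(T_s)_{s\in\A}$ translates the second coordinate, with $(x,s+f(x))$ identified with $(Rx,s)$. It is ergodic because $R$ is.

Given a step function $\xi:\T\to U(N)$, extend each $F\in L^2(X,\C^N)$ to $\T\times\A$ by the rule $F(x,s+f(x))=\xi(x)F(Rx,s)$. Thus
\begin{equation}\label{rule}
F(x,s+f^{(k)}(x))=\xi^{(k)}(x)F(R^kx,s),\qquad k\ge0.
\end{equation}
The formula $U_\xi^sF(x,s'):=F(x,s'+s)$ defines a unitary representation $U_\xi$ of $\A$, and $|U^s_\xi F|=|F|\circ T_s$. For fixed $s$, the operator $U^s_\xi$ involves only boundedly many translates of $\xi$. Hence $U^s_{\xi_l}\to U_\xi^s$ strongly whenever $\xi_l\to\xi$ in measure.

Let $\pi$ be a step function with values in the permutations of a finite set $\Omega$. The special action under $f$ over the map $(x,y)\mapsto(Rx,\pi(x)y)$ will be called a \emph{step extension} of $T$. It acts on $X\times\Omega$. If $\A=\Z$, this space is a finite union of intervals, and placing them side by side turns the extension into an interval exchange. If $\A=\R$, cut $X\times\Omega$ into rectangles over the intervals on which $f$ is constant and the base map is a translation. Glue the tops to the bottoms by the base map, and glue the two vertical sides of each rectangle to each other. The extension is then, modulo a null set, the vertical flow of a compact translation surface. This surface has vertical saddle connections, and it is connected if the flow is ergodic.

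We need two auxiliary lemmata. The first is a matrix form of the method of periodic approximations \cite{KaS}.

\begin{lemma}\label{hol}
Let $\cJ$ be adapted to $f$ and to unitary step functions $\xi$ and $\xi'$. Assume that $\Theta_j(\xi)=\Theta$ and $\Theta_j(\xi')=\Theta'$ for all $j\in\cJ$.
\begin{enumerate}
\item[(i)] If $\Theta$ has no multiple eigenvalues then $U_\xi$ has a simple spectrum.
\item[(ii)] If $\Theta$ and $\Theta'$ have no common eigenvalue then $U_\xi$ and $U_{\xi'}$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\in\cJ$ be large and write $q=q_j$. Choose $\eta_j\to0$ with $\eta_j>\varepsilon_j+|q_jc|_\T$ for every discontinuity $c$ of $f,\xi,\xi'$. Put $B:=[\eta_j/q,(1-\eta_j)/q)$. By \eqref{close}, for $0\le i<q$ the arc $R^iB$ lies in the cell with midpoint $x_{j,i}$, and $f,\xi,\xi'$ take on it the same values as at $x_{j,i}$. Therefore $f^{(q)}=h_j:=\Sigma_j(f)$ and $\xi^{(q)}=\Theta$ on $B$. The set $B\times[0,h_j)$ is identified with the union of the $q$ disjoint columns of $X$ over $B,\dots,R^{q-1}B$.

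Let $\cH_j$ consist of those $F\in L^2(X,\C^N)$ which vanish outside these columns and do not depend on $x$ within each column. The widths of the columns tend to $0$ and their total measure tends to $1$. Hence $\operatorname{dist}(F,\cH_j)\to0$ for every $F$. By \eqref{rule}, the elements of $\cH_j$ are parametrized by the functions $\widetilde F\in L^2([0,h_j),\C^N)$ via
$$
F(x,s)=\widetilde F(s),\qquad (x,s)\in B\times[0,h_j).
$$
For a matrix $M$, let $M*F\in\cH_j$ correspond to $M\widetilde F$.

Put $B':=B\cap R^{-q}B$. Then $|B'|/|B|\to1$ by \eqref{close}. If $F\in\cH_j$ then, by \eqref{rule}, the functions $U_\xi^{h_j}F$ and $\Theta*F$ coincide on $B'\times[0,h_j)$. Both have the norm $\|F\|$, and this set carries the proportion $|B'|/|B|$ of the squared norm. So their difference has norm at most $\delta_j\|F\|$, where $\delta_j:=2(1-|B'|/|B|)^{1/2}\to0$. Iterating, for each polynomial $Q$ we find a constant $C_Q$ with
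\begin{equation}\label{poly}
\|Q(U_\xi^{h_j})F-Q(\Theta)*F\|\le C_Q\delta_j\|F\|,\qquad F\in\cH_j.
\end{equation}
The same holds for $\xi'$ and $\Theta'$.

(ii) Take $Q$ with $Q(\Theta)=I$ and $Q(\Theta')=0$. By \eqref{poly}, $Q(U^{h_j}_\xi)\to I$ and $Q(U^{h_j}_{\xi'})\to0$ strongly. Hence every intertwining operator vanishes.

(i) Take a unit cyclic vector $w$ for $\Theta$, and polynomials $Q_1,\dots,Q_N$ such that the vectors $Q_m(\Theta)w$ form an orthonormal basis of $\C^N$. Divide $[0,h_j)$ into intervals of equal length $\ell_j$, where $\ell_j=1$ if $\A=\Z$. Let $\cH_j'$ consist of those $F\in\cH_j$ for which $\widetilde F$ is constant on each of these intervals. If $\A=\R$, we take $\ell_j$ so small that still $\operatorname{dist}(F,\cH'_j)\to0$ for every $F$.

Let $\mathcal Z_j$ be the cyclic subspace generated by the vector with $\widetilde F=1_{[0,\ell_j)}w$. The operators $U_\xi^{-i\ell_j}$ move this vector up the tower. So $\mathcal Z_j$ contains every $F\in\cH'_j$ for which $\widetilde F$ takes values in $\C w$. Applying \eqref{poly} to $Q_1,\dots,Q_N$, we see that every $F\in\cH_j'$ lies within $\sum_mC_{Q_m}\delta_j\|F\|$ of $\mathcal Z_j$. Thus $\operatorname{dist}(F,\mathcal Z_j)\to0$ for all $F$.

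This implies simplicity by the usual argument. If the spectrum were not simple, the spectral decomposition would contain two unit vectors whose fibers are orthogonal and of equal length almost everywhere. A cyclic subspace has fibers of dimension at most one. So the squared distances from these two vectors to it would add up to at least $1$.
\end{proof}

The second lemma is a finite version of the algebraic lemmata of \cite{KwL}, \cite{KaL} and \cite{Da2}. We include the proof because we need the group to be a vector space over a large field.

\begin{lemma}\label{alg}
Let $E\subset\mathbb N$ be finite, $n:=\max E\ge2$, and let $r$ be the product of the elements of $E$. There are a prime $p>(nr)^3$, a finite vector space $K$ over $\mathbb F_p$, a linear automorphism $v$ of $K$ with $v^r=I$, and a subspace $H$ of the dual space $K^*$ such that
$$
\big\{\#(\{\chi\circ v^i\mid i\in\Z\}\cap H)\ \big|\ 0\ne\chi\in H\big\}=E
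$$
and $\chi\circ v\ne\chi$ for every non-zero $\chi\in H$.
\end{lemma}

\begin{proof}
Write $E=\{m_1,\dots,m_u\}$ with $m_1=n$. Put $r_0:=1$ and $r_l:=m_1\cdots m_l$. Take a prime $p>(nr)^3$ with $p\equiv1\pmod r$, and elements $\lambda_l\in\mathbb F_p\setminus\{0\}$ of multiplicative order $m_l$. Let
$$
K^*:=\bigoplus_{l=1}^u\mathbb F_p[y]/(y^{r_{l-1}}-\lambda_l).
$$
Let the adjoint of $v$ be the multiplication by $y$, and let $H$ consist of the tuples of constants. Since $y^{r_l}=1$ in the $l$-th summand, $v^r=I$.

Suppose that the last non-zero component of $\chi\in H$ is the $l$-th one. Then $y^i\chi\in H$ only if $r_{l-1}$ divides $i$. Multiplication by $y^{r_{l-1}}$ fixes the earlier components and multiplies the $l$-th one by $\lambda_l$. Hence the orbit of $\chi$ meets $H$ in exactly $m_l$ points. The whole orbit has $r_l\ge2$ points.
\end{proof}

\section{Construction of the base action}

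In this section and the next one, $n$ and $r$ are arbitrary positive integers. If $\A=\Z$, put $\rho:=1$. If $\A=\R$, fix $\rho>0$ with $1/\rho\notin\mathbb Q+\mathbb Q\alpha$.

Choose $(\beta,\gamma)\in(0,1)^2$ such that every point of $(\R/\Z)\times(\R/r\Z)$ is a limit point of the sequence $(q_j\beta,q_j\gamma)$. Such pairs form a residual set because $q_j\to\infty$. Fix infinite sets $\cJ_*$ and $\cJ_d$, $d\in\Z_r$, with
$$
(q_j\beta,q_j\gamma)\to(1/2,0)\ \text{ along }\cJ_*,\qquad
(q_j\beta,q_j\gamma)\to(0,d)\ \text{ along }\cJ_d.
$$
From now on,
$$
\varphi:=1_{[0,\beta)},\qquad f:=1+\rho\varphi,\qquad \kappa:=1_{[0,\gamma)}\bmod r,
$$
and $T$ is the special action under $f$. The set $\cJ_d$ is adapted to $f$ and $\kappa$. By \eqref{count}, $\Sigma_j(\kappa)=d$ for all large $j\in\cJ_d$.

For $b\in\Z_r$, let $\xi_b:=\exp(2\pi\mathrm i b\kappa/r)$ and $V_b:=U_{\xi_b}$. Then $V_0$ is the Koopman representation of $T$ on the whole of $L^2(X)$. Put
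$$
h_j:=q_j+\rho\lfloor q_j\beta\rfloor,\qquad A_j:=\{x\in\T\mid \{q_jx\}<1/2\},
$$
where $\{\cdot\}$ denotes the fractional part. Let $P_j$ be the operator of multiplication by $1_{A_j}(x)$ in $L^2(X)$. Clearly, $P_j\to\frac12I$ weakly.

\begin{lemma}\label{two}
As $j\to\infty$ along $\cJ_*$,
\begin{enumerate}
\item[(i)] $\varphi^{(q_j)}=\lfloor q_j\beta\rfloor+1_{A_j}$ outside a set whose measure tends to $0$;
\item[(ii)] $(V_b^{h_j}-I)(I-P_j)\to0$ and $(V_b^{h_j+\rho}-I)P_j\to0$ strongly, for each $b\in\Z_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=q_j$. For $0<c<1$,
$$
\sum_{i=0}^{q-1}1_{[0,c)}(x+i\alpha_j)=\lfloor qc\rfloor+1_{[0,\{qc\})}(\{qx\}).
$$
By \eqref{close}, replacing $\alpha_j$ with $\alpha$ changes this sum on a set of measure at most $2\varepsilon_j$. Taking $c=\beta$ we obtain (i). Taking $c=\gamma$ we obtain that $\xi_b^{(q)}=1$ outside a set whose measure tends to $0$. Moreover, $|q^2\alpha|_\T\le\varepsilon_j$. Thus, outside a set whose measure tends to $0$,
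$$
f^{(q)}=h_j+\rho1_{A_j},\qquad \xi_b^{(q)}=1,\qquad f\circ R^q=f,\qquad 1_{A_j}\circ R^q=1_{A_j}.
$$
It suffices to check (ii) on functions $F$ that are bounded and uniformly continuous on $X$. Put $F':=(I-P_j)F$. If $x\notin A_j$ and $x$ is not exceptional, then \eqref{rule} gives
$$
V_b^{h_j}F'(x,s)=F(R^qx,s),\qquad 0\le s<f(x).
$$
Since $|q\alpha|_\T\to0$, it follows that $\langle V_b^{h_j}F',F'\rangle-\|F'\|^2\to0$. Hence $\|V_b^{h_j}F'-F'\|\to0$. For $P_jF$ we argue in the same way with $x\in A_j$ and the time $h_j+\rho$.
\end{proof}

\begin{proposition}\label{base}
The representations $V_b$, $b\in\Z_r$, have simple spectra and are pairwise disjoint. They have no eigenvectors other than the constants for $b=0$.
\end{proposition}

\begin{proof}
Along $\cJ_1$ we eventually have $\Theta_j(\xi_b)=\exp(2\pi\mathrm ib/r)$. So the first assertion follows from Lemma \ref{hol}.

Suppose that $V_b^sF=z(s)F$ for all $s$, where $z\in\widehat\A$ and $F\ne0$. Then $|F|$ is $T$-invariant and hence constant. Apply the two operators of Lemma \ref{two}(ii) to $F$ and take the inner product with $F$. Since $P_j\to\frac12I$ weakly, we get $z(h_j)\to1$ and $z(h_j+\rho)\to1$. Thus $z(\rho)=1$. If $\A=\Z$, this means that $z=1$.

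If $\A=\R$, write $z(s)=e^{2\pi\mathrm i\lambda s}$, so that $\lambda\in\rho^{-1}\Z$. The function $F^r$ is an eigenvector of $V_0$. It has the form $z(s)^rG(x)$ with
$$
G(Rx)=z(f(x))^rG(x)=e^{2\pi\mathrm ir\lambda}G(x).
$$
Therefore $r\lambda\in\Z+\Z\alpha$, and $\lambda=0$ by the choice of $\rho$.

In both cases $F$ is invariant. Since $V_0$ has an invariant vector, disjointness yields $b=0$. Then $F$ is constant.
\end{proof}

\section{Rokhlin problem on multiplicities for interval exchanges}

For $t\in\T$ we consider the integer valued step function
$$
\psi_t(x):=\varphi(x+t)-\varphi(x).
$$
Given $b\in\Z_r$ and $\zeta\in\C$ with $\zeta^n=1$, we denote by $V[t]$ the representation $U_{\xi_b\zeta^{\psi_t}}$. The dependence on $b$ and $\zeta$ is suppressed in this and the related notation. Thus $V[0]=V_b$, and $V[t]^s$ is strongly continuous in $t$. Let $\sigma^t_F$ be the spectral measure of $F$ for $V[t]$. Let $\Pi_t$ be the orthogonal projection onto the $V[t]$-invariant vectors.

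For an integer $k\ge0$ we have $\psi_{k\alpha}=\varphi^{(k)}\circ R-\varphi^{(k)}$. Hence the operator $W_k$ of multiplication by $\zeta^{\varphi^{(k)}(x)}$ satisfies $W_kV[k\alpha]^s=V_b^sW_k$. In particular,
\begin{equation}\label{conj}
\sigma_F^{k\alpha}=\sigma^0_{W_kF},\qquad \|\Pi_{k\alpha}F\|=\|\Pi_0W_kF\|.
\end{equation}
For a complex measure $\nu$ on $\widehat\A$ we put
$$
\|\nu\|_*:=\int|z(\rho)-1|\,d|\nu|(z).
$$
The weight vanishes exactly on the set $Z:=\{z\mid z(\rho)=1\}$. This set is $\{1\}$ if $\A=\Z$ and is countable if $\A=\R$.

The next lemma is the key step of the paper.

\begin{lemma}\label{key}
Fix $b$, $\zeta$, an integer $k\ge0$ and $F\in L^2(X)$. As $j\to\infty$ along $\cJ_*$,
$$
\big\|\sigma_F^{(k+q_j)\alpha}-\sigma_F^{k\alpha}\big\|_*\to0
\qquad\text{and}\qquad
\|\Pi_{(k+q_j)\alpha}F\|\to\frac{|1+\zeta|}2\,\|\Pi_{k\alpha}F\|.
$$
\end{lemma}

\begin{proof}
Put $G:=W_kF$, $G_j':=(I-P_j)G$ and $G_j'':=P_jG$. We have $\varphi^{(k+q_j)}=\varphi^{(k)}+\varphi^{(q_j)}\circ R^k$. The measure of $A_j\triangle R^{-k}A_j$ is at most $2k|q_j\alpha|_\T$, which tends to $0$. So Lemma \ref{two}(i) gives
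\begin{equation}\label{phase}
\big\|W_{k+q_j}F-\zeta^{\lfloor q_j\beta\rfloor}(G_j'+\zeta G_j'')\big\|\to0.
\end{equation}
The total variation distance between the spectral measures of two vectors $F_1,F_2$ is at most $(\|F_1\|+\|F_2\|)\|F_1-F_2\|$. By \eqref{conj} and \eqref{phase}, for the first assertion it therefore suffices to estimate
$$
\sigma^0_{G_j'+\zeta G_j''}-\sigma^0_{G_j'+G_j''}=2\operatorname{Re}\big((\bar\zeta-1)\nu_j\big).
$$
Here $\nu_j$ is the complex measure with $\int z(s)\,d\nu_j(z)=\langle V_b^sG_j',G_j''\rangle$. For every $z\in\widehat\A$,
$$
|z(\rho)-1|=|z(h_j+\rho)-z(h_j)|\le|z(h_j)-1|+|z(h_j+\rho)-1|.
$$
The Cauchy--Schwarz inequality for spectral measures now yields
$$
\|\nu_j\|_*\le\|(V_b^{h_j}-I)G_j'\|\,\|G_j''\|+\|G_j'\|\,\|(V_b^{h_j+\rho}-I)G_j''\|.
$$
The right-hand side tends to $0$ by Lemma \ref{two}(ii).

Next, $G_j'+\zeta G''_j\to\frac{1+\zeta}2G$ weakly. By Proposition \ref{base}, $\Pi_0$ has rank at most one. So the second assertion follows from \eqref{conj} and \eqref{phase}.
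\end{proof}

Let $D:=\Z_n\times\Z_r$. For a step function $\omega:\T\to D$, denote by $T_\omega$ the step extension of $T$ defined by the map $(x,\tau)\mapsto(Rx,\tau+\omega(x))$ of $\T\times D$.

\begin{proposition}\label{homog}
There is $t\in\T$ such that $\omega:=(\psi_t\bmod n,\ \kappa)$ has the following properties.
\begin{enumerate}
\item[(i)] For each $d\in\Z_r$ there is an infinite set $\cJ_d'$ which is adapted to $f$ and $\omega$ and such that $\Sigma_j(\omega)=(0,d)$ for all $j\in\cJ_d'$.
\item[(ii)] The action $T_\omega$ is weakly mixing and $\cM(T_\omega)=\{n\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F_1,F_2,\dots$ be dense in $L^2(X)$. Fix $\theta\in(0,1)$ which exceeds $|1+\zeta|/2$ for all $n$-th roots of unity $\zeta\ne1$. We construct inductively integers $k_l$ and nested closed arcs $\Gamma_l$ such that $t_l:=k_l\alpha$ is an interior point of $\Gamma_l$. We start with $k_0:=0$ and $\Gamma_0:=\T$. The conditions below are imposed for all $b\in\Z_r$, all $n$-th roots of unity $\zeta\ne1$ and all $1\le i\le l$. So there are finitely many of them at each step.

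Suppose that $k_l$ and $\Gamma_l$ are defined. Put $k_{l+1}:=k_l+q_j$ with $j\in\cJ_*$. By \eqref{close} and Lemma \ref{key}, if $j$ is large enough then $t_{l+1}$ is interior to $\Gamma_l$ and
\begin{enumerate}
\item[(A1)] $\|\sigma_G^{t_{l+1}}-\sigma_G^{t_l}\|_*<2^{-l}$ for $G=W_{k_m}^{-1}F_i$, $0\le m\le l$;
\item[(A2)] $\|\Pi_{t_{l+1}}F_i\|\le\theta\|\Pi_{t_l}F_i\|+2^{-l}$.
\end{enumerate}
Next choose an integer $L_l>0$ and indices $j(l,d)\in\cJ_d$, $j(l,d)>l$, such that for $t=t_{l+1}$
\begin{enumerate}
\item[(A3)] $\big\|L_l^{-1}\int_{[0,L_l)}V[t]^sF_i\,ds\big\|<\|\Pi_{t_{l+1}}F_i\|+2^{-l}$;
\item[(A4)] $|q_{j(l,d)}t|_\T<2^{-l}$ for all $d\in\Z_r$.
\end{enumerate}
This is possible by the mean ergodic theorem and because $|q_jt_{l+1}|_\T\le k_{l+1}|q_j\alpha|_\T\to0$. Both conditions are open in $t$. Let $\Gamma_{l+1}\subset\Gamma_l$ be a closed arc of length less than $2^{-l}$, centered at $t_{l+1}$, on which they hold. Finally, let $t:=\lim t_l$. Then (A3) and (A4) hold for this $t$ and every $l$.

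The discontinuities of $\psi_t$ are among $0,\beta,-t,\beta-t$. By (A4), the set $\{j(l,d)\mid l\ge0\}$ is adapted to $f$ and $\psi_t$. Also, $\psi_t$ is the difference of the indicators of two arcs of length $\beta$. So \eqref{count} gives $\Sigma_j(\psi_t)=0$ for all large $j$ in this set. Discarding finitely many indices we obtain $\cJ'_d$, which proves (i). By Lemma \ref{hol}(i) with $N=1$, each $V[t]$ has a simple spectrum.

Fix $b$ and $\zeta\ne1$. Let $\sigma_b$ be a measure of maximal spectral type of $V_b$. We verify three claims.

\smallskip
\emph{Claim 1. Outside $Z$, the maximal spectral type of $V[t]$ is equivalent to $\sigma_b$.}

Let $G=W_{k_m}^{-1}F_i$. By (A1), the measures $|z(\rho)-1|\,d\sigma_G^{t_l}(z)$ converge in total variation as $l\to\infty$. On the other hand, $V[t_l]^s\to V[t]^s$ strongly for each $s$. Hence $\sigma_G^{t_l}\to\sigma^t_G$ weakly, i.e. against bounded continuous functions. It follows that
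\begin{equation}\label{tv}
\|\sigma^t_G-\sigma_G^{t_l}\|_*\le2^{1-l}\qquad\text{for all }l\ge\max(i,m).
\end{equation}
First take $m=0$, so that $G=F_i$. By \eqref{conj}, $\sigma_{F_i}^{t_l}\ll\sigma_b$ for all $l$. Then \eqref{tv} shows that $\sigma^t_{F_i}\ll\sigma_b$ outside $Z$.

Conversely, let a Borel set $C\subset\widehat\A\setminus Z$ be null for the maximal spectral type of $V[t]$. Take $l=m\ge i$. Then $\sigma_G^{t_m}=\sigma^0_{F_i}$ by \eqref{conj}, and \eqref{tv} gives
$$
\int_C|z(\rho)-1|\,d\sigma^0_{F_i}(z)\le2^{1-m}.
$$
Letting $m\to\infty$ we obtain $\sigma^0_{F_i}(C)=0$. As the $F_i$ are dense, the claim follows.

\smallskip
\emph{Claim 2. $V[t]$ has no non-zero invariant vector.}

By (A2), $\|\Pi_{t_l}F_i\|\to0$ as $l\to\infty$. The projection $\Pi_t$ maps the average in (A3) to $\Pi_tF_i$. Hence $\|\Pi_tF_i\|\le\|\Pi_{t_{l+1}}F_i\|+2^{-l}\to0$, and $\Pi_t=0$.

\smallskip
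\emph{Claim 3. $V[t]$ has no eigenvalue in $Z$.}

If $\A=\Z$, this is Claim 2. Let $\A=\R$, and let $F$ be an eigenvector with eigenvalue $z$. Then $|F|$ is constant, and $F^{nr}$ is an eigenvector of $V_0$ with eigenvalue $z^{nr}$. By Proposition \ref{base}, $z^{nr}=1$. Thus $z=1$, contrary to Claim 2.

\smallskip
Recall that $Z$ is countable and that $\sigma_b$ has no atoms, apart from the atom of $\sigma_0$ at $1$. By Claims 1 and 3, for $\zeta\ne1$ the maximal spectral type of $V[t]$ is that of the continuous part of $\sigma_b$. For $\zeta=1$ we have $V[t]=V_b$.

Decomposing over the characters of $D$, we see that the Koopman representation of $T_\omega$ is the direct sum of the $V[t]$ over all pairs $(b,\zeta)$. Remove the constants. Then each $b$ contributes $n$ summands with simple spectrum and one and the same continuous spectral type. The types for different $b$ are mutually singular by Proposition \ref{base}. This proves (ii).
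\end{proof}

\section{Construction of the twisted cocycle}

Let $E,n,r,p,K,v,H$ be as in Lemma \ref{alg}. Let $\omega$ and $\cJ_d'$ be given by Proposition \ref{homog} for these $n$ and $r$. Denote by $\Lambda$ the $\mathbb F_p$-space of all maps $\Z_n\to K$. The group $D$ acts on $\Lambda$ linearly by
$$
((a,b)\cdot g)(a'):=v^bg(a+a').
$$
To each $c=(c_g)_{g\in\Lambda}\in(0,1)^\Lambda$ we associate the step function
$$
\Phi_c:=\sum_{g\in\Lambda}1_{[0,c_g)}\,g:\ \T\to\Lambda
$$
and the vectors
$$
u_j(c):=\sum_{i=0}^{q_j-1}\omega_{j,i}\cdot\Phi_c(x_{j,i}),\qquad\text{where }\ \omega_{j,i}:=\sum_{i'<i}\omega(x_{j,i'}).
$$
We call a subset of $\Lambda$ \emph{thin} if it is a union of at most $(nr)^2$ kernels of non-zero linear functionals.

\begin{lemma}\label{generic}
There is $c\in(0,1)^\Lambda$ with the following property. For each $d\in\Z_r$ and each thin set $\mathcal B$, there are a vector $u\notin\mathcal B$ and an infinite subset of $\cJ_d'$ which is adapted to $\Phi_c$ and on which $u_j(c)=u$.
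\end{lemma}

\begin{proof}
Fix $d$, $\mathcal B$ and an integer $m>2$. Let $O$ be the set of those $c$ for which there is $j\in\cJ'_d$ with
$$
j>m,\qquad \max_{g\in\Lambda}|q_jc_g|_\T<1/m,\qquad u_j(c)\notin\mathcal B.
$$
The function $u_j$ is locally constant as long as no $c_g$ is the midpoint of a cell. Hence $O$ is open.

We show that $O$ is dense. Given a point of $(0,1)^\Lambda$ and a large $j\in\cJ_d'$, approximate the point within $1/q_j$ by a point $c$ whose coordinates are multiples of $1/q_j$. Consider those $g\in\Lambda$ for which $u_j(c)+\tau\cdot g\in\mathcal B$ for some $\tau\in D$. They lie in at most $(nr)^3$ affine hyperplanes, each of which has $\#\Lambda/p$ points. Since $p>(nr)^3$, some $g$ lies in none of them. Increase the coordinate $c_g$ by $1/q_j$. The arc $[0,c_g)$ gains exactly one midpoint $x_{j,i}$. So $u_j(c)$ is replaced with $u_j(c)+\omega_{j,i}\cdot g\notin\mathcal B$. The new point belongs to $O$.

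By the Baire theorem, there is a $c$ that lies in $O$ for all $d$, $\mathcal B$ and $m$. As $\Lambda$ is finite, we can make $u_j(c)$ constant by passing to a subsequence.
\end{proof}

Fix such a $c$ and write $\Phi:=\Phi_c$. Let $\widetilde T$ be the step extension of $T$ defined by the map
$$
(x,(a,b),k)\mapsto\big(Rx,\ (a,b)+\omega(x),\ k+v^b\,\Phi(x)(a)\big)
$$
of $\T\times D\times K$. It is a $K$-extension of $T_\omega$. The symmetry $b\mapsto b+1$ of $T_\omega$ twists its cocycle by $v$.

Put $\mathbf e(y):=\exp(2\pi\mathrm iy/p)$ for $y\in\mathbb F_p$. For $\chi\in K^*$, $g\in\Lambda$ and $\tau\in D$, define unitary operators on $\C^D$ by
$$
(M_\chi(g)w)(a,b):=\mathbf e\big(\chi(v^bg(a))\big)\,w(a,b),\qquad (S_\tau w)(\tau'):=w(\tau'+\tau).
$$
Then $M_\chi(g+g')=M_\chi(g)M_\chi(g')$ and
\begin{equation}\label{comm}
S_\tau M_\chi(g)S_\tau^{-1}=M_\chi(\tau\cdot g),\qquad S_{(0,1)}M_\chi(g)S_{(0,1)}^{-1}=M_{\chi\circ v}(g).
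\end{equation}
The Koopman representation of $\widetilde T$ preserves the space of functions of the form $F(x,s,\tau)\,\mathbf e(\chi(k))$. Its restriction to this space is
$$
U_\chi:=U_{\Xi_\chi},\qquad\text{where }\ \Xi_\chi(x):=M_\chi(\Phi(x))S_{\omega(x)}.
$$
The first relation in \eqref{comm} and Proposition \ref{homog}(i) imply that
\begin{equation}\label{theta}
\Theta_j(\Xi_\chi)=M_\chi(u_j(c))\,S_{(0,d)},\qquad j\in\cJ_d'.
\end{equation}

\section{Proof of the main results (Theorems \ref{main} and \ref{flows})}

We first construct a weakly mixing step extension of $T$ whose set of multiplicities is $E$. If $E=\{n\}$, we take $T_\omega$ from Proposition \ref{homog} with $r=1$.

Suppose now that $\#E>1$, and use the objects of Section 4. Let $K_0\subset K$ be the annihilator of $H$. Let $\overline T$ be the quotient of $\widetilde T$ that acts on $X\times D\times K/K_0$. It is again a step extension of $T$. The Koopman representations of $\widetilde T$ and $\overline T$ are
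$$
\bigoplus_{\chi\in K^*}U_\chi\qquad\text{and}\qquad\bigoplus_{\chi\in H}U_\chi
$$
respectively. We claim that the following hold for $\chi,\chi'\in K^*$.
\begin{enumerate}
\item[(i)] On the orthocomplement of the constants, $U_0$ has a continuous homogeneous spectrum of multiplicity $n$.
\item[(ii)] If $\chi\ne0$ then $U_\chi$ has a simple spectrum.
\item[(iii)] $U_\chi$ and $U_{\chi\circ v}$ are unitarily equivalent.
\item[(iv)] If $\chi$ and $\chi'$ lie in different $v$-orbits then $U_\chi$ and $U_{\chi'}$ are disjoint.
\end{enumerate}

Since $U_0$ is the Koopman representation of $T_\omega$, (i) is Proposition \ref{homog}(ii). By the second relation in \eqref{comm}, the constant matrix $S_{(0,1)}$ conjugates $\Xi_\chi$ to $\Xi_{\chi\circ v}$. This gives (iii).

To prove (ii), let $r'$ be the length of the orbit of $\chi$. It divides $r$. The $nr'$ linear functionals
$$
\Lambda\ni u\mapsto\chi(v^bu(a)),\qquad a\in\Z_n,\quad 0\le b<r',
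$$
are pairwise distinct. So the set $\mathcal B$ on which two of them agree is thin. Apply Lemma \ref{generic} to $\mathcal B$ and $d=r'\bmod r$. By \eqref{theta}, we obtain a set adapted to $f$ and $\Xi_\chi$ on which
$$
\Theta_j(\Xi_\chi)=\Theta:=M_\chi(u)S_{(0,r')},\qquad u\notin\mathcal B.
$$
For each pair $(a,b)$ as above, the functions supported on $\{a\}\times(b+r'\Z_r)$ form a $\Theta$-invariant subspace. On it, $M_\chi(u)$ is a scalar and $S_{(0,r')}$ is a cyclic permutation of $r/r'$ coordinates. Hence the eigenvalues of $\Theta$, counted with multiplicity, are
$$
\mathbf e\big(\chi(v^bu(a))\big)\,\lambda,\qquad a\in\Z_n,\quad 0\le b<r',\quad \lambda^{r/r'}=1.
$$
The first factors are pairwise distinct $p$-th roots of unity, and $p$ does not divide $r$. So these eigenvalues are pairwise distinct. Now (ii) follows from Lemma \ref{hol}(i).

To prove (iv), consider the $(nr)^2$ functionals
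$$
u\mapsto\chi(v^bu(a))-\chi'(v^{b'}u(a')),\qquad (a,b),(a',b')\in D.
$$
None of them is zero. For $a=a'$ this is because the orbits of $\chi$ and $\chi'$ differ. For $a\ne a'$ it is because $\chi$ and $\chi'$ do not both vanish. Apply Lemma \ref{generic} to the union of their kernels and $d=0$. Along the resulting set, $\Theta_j(\Xi_\chi)=M_\chi(u)$ and $\Theta_j(\Xi_{\chi'})=M_{\chi'}(u)$. These diagonal matrices have no common eigenvalue. So (iv) follows from Lemma \ref{hol}(ii).

Claims (i)--(iv) and Lemma \ref{alg} yield
$$
\cM(\overline T)=\{n\}\cup\big\{\#(\{\chi\circ v^i\mid i\in\Z\}\cap H)\ \big|\ 0\ne\chi\in H\big\}=E.
$$

We check that $\overline T$ is weakly mixing. By (iv), $U_\chi$ has no non-zero invariant vector if $\chi\ne0$, since $U_0$ has one. Together with (i), this shows that $\widetilde T$ is ergodic. Hence all eigenvalues of $\widetilde T$ are simple. Let $0\ne\chi\in H$. Then $\chi\circ v\ne\chi$ by Lemma \ref{alg}. By (iii), an eigenvalue of $U_\chi$ would also be an eigenvalue of $U_{\chi\circ v}$, and so a multiple eigenvalue of $\widetilde T$. Thus $U_\chi$ has a continuous spectrum, and $\overline T$ is weakly mixing by (i).

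For $\A=\R$, a step extension is a translation flow, as explained in Section 1. This proves Theorem \ref{flows}.

For $\A=\Z$, a step extension is an interval exchange. We show that ours is uniquely ergodic. Since $R$ is uniquely ergodic, any invariant probability measure of the extension projects to $\mu$. The fibers are finite, so this measure is absolutely continuous with respect to Lebesgue measure. By ergodicity, the two measures coincide.

It remains to count the intervals when $E=\{n\}$ and $r=1$. The space consists of $n$ copies of $X$. In each copy, the interval $[0,\beta)\times\{0\}$ is moved one level up. The remaining points are parametrized by $x\in[0,1)$. They are cut by the points $\beta$, $-\alpha$, $-t$ and $\beta-t$, taken modulo $1$, into at most five intervals, each of which is translated. So there are at most $6n$ intervals. This proves Theorem \ref{main}. \qed

\end{document}
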